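\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathcal A}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}

\title[Boussinesq equations with vertical dissipation]
{Existence and non-selection of Leray solutions of the 2D Boussinesq equations with vertical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional Boussinesq equations with only vertical dissipation as a limit of the fully dissipative ones. For all initial data in $L^2\cap L^\infty(\R^2)$, we prove strong compactness as the horizontal dissipation tends to zero. This gives global weak solutions with the energy equality, without the horizontal derivative of the data assumed in [J.~Li, E.~S.~Titi, Arch. Ration. Mech. Anal., \textbf{220} (2016), 983--1001]. We then prove that the limit itself can fail to exist. For a set of H\"older continuous initial velocities that is dense in the energy space, the fully dissipative solutions accumulate at a continuum of distinct solutions. There is no external force, and the data do not depend on the viscosity. Both results include the Navier--Stokes equations. The second rests on a discretely self-similar instability, which is found by means of the Phragm\'en--Lindel\"of principle.
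\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Buoyancy-driven flows in the atmosphere and the ocean are commonly described by the Boussinesq equations, with different eddy coefficients in the horizontal and vertical directions, see, e.g., Pedlosky \cite{PED}. In $\R^2$ the system is
\begin{equation}\label{gbe}
\left\{\begin{array}{l}
\partial_tu+(u\cdot\nabla)u+\nabla p-\nu_1\partial_x^2u-\nu_2\partial_y^2u=\theta e_2,\\
\dv u=0,\\
\partial_t\theta+u\cdot\nabla\theta-\kappa_1\partial_x^2\theta-\kappa_2\partial_y^2\theta=0.
\end{array}\right.
\end{equation}
Here $u=(u_1,u_2)$ is the velocity, $p$ the pressure, $\theta$ the temperature, $e_2=(0,1)$, and $\nu_i,\kappa_i\ge0$.

If all four coefficients are positive, every $L^2$ datum has a unique global solution, see Cannon--DiBenedetto \cite{CD} and Temam \cite{TEM}. If all vanish, singularities can form, as Chen--Hou \cite{CH} showed in the presence of a boundary. Between these extremes, Hou--Li \cite{HL} and Chae \cite{CHAE} proved global regularity with full viscosity and no diffusivity, and Danchin--Paicu \cite{DP1} reached $L^2$ data in that case. Horizontal viscosity alone suffices for regular data, see Danchin--Paicu \cite{DP2} and Larios--Lunasin--Titi \cite{LLT}. For vertical dissipation, $\nu_1=\kappa_1=0<\nu_2,\kappa_2$, Cao--Wu \cite{CW} proved global well-posedness in $H^2$. Li--Titi \cite{LT} reduced the hypothesis to $(u_0,\theta_0,\partial_xu_0,\partial_x\theta_0)\in L^2$, the derivative being what their uniqueness proof requires.

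The same derivative is assumed for the Navier--Stokes equations with viscosity in one direction by Liang--Zhang--Zhu \cite{LZZ} and Cao--Guo \cite{CG}. Without it, the energy gives no compactness in $x$, and Leray's argument does not identify the limit of $u_2^2$. Demmel--Wiedemann \cite{DW} recently proved, for $\theta=0$, that every weak solution in the energy class satisfies the energy equality. They record that both existence and uniqueness in this class are open.

Our aim is to find out what happens when the derivative is dropped. We regard the system with vertical dissipation,
\begin{equation}\label{main}
\partial_tu+(u\cdot\nabla)u+\nabla p-\partial_y^2u=\theta e_2,\qquad
\dv u=0,\qquad
\partial_t\theta+u\cdot\nabla\theta-\partial_y^2\theta=0,
\end{equation}
as the limit that it is meant to model. For $\eps\in(0,1]$, let $(u^\eps,\theta^\eps)$ be the unique solution of
\begin{equation}\label{visc}
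\text{system \eqref{gbe} with }\ \nu_1=\kappa_1=\eps,\quad\nu_2=\kappa_2=1,\qquad (u,\theta)|_{t=0}=(u_0,\theta_0).
\end{equation}

We write $z=(x,y)$, and $\|\cdot\|_r$ for the norm of $L^r(\R^2)$. In $L^p_xL^q_y$ the norm in $y$ is taken first. Initial velocities are always divergence free. A \emph{Leray solution} of \eqref{main} is a distributional solution $(u,\theta)\in C([0,\infty);L^2)$ such that, for all $t$,
\begin{equation}\label{ee}
\frac12\|(u,\theta)(t)\|_2^2+\int_0^t\|\partial_y(u,\theta)\|_2^2ds=\frac12\|(u_0,\theta_0)\|_2^2+\int_0^t\!\!\int_{\R^2}\theta u_2\,dzds .
\end{equation}
Our main results are the following.

\begin{theorem}\label{thm1}
Let $(u_0,\theta_0)\in L^2\cap L^\infty(\R^2)$. Every sequence $\eps_n\to0$ has a subsequence along which $(u^\eps,\theta^\eps)$ converges in $C([0,T];L^2)$, for every $T$, to a global Leray solution of \eqref{main} with data $(u_0,\theta_0)$. Moreover,
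$$\lim_{\eps\to0}\eps\int_0^T\|\partial_x(u^\eps,\theta^\eps)\|_2^2dt=0.$$
\end{theorem}

\begin{theorem}\label{thm2}
Let $\theta_0\in L^2\cap L^\infty(\R^2)$, let $g\in C_c^\infty(\R^2\setminus\{0\})$ be divergence free, and let $\delta>0$. There is a divergence free $v$ with
$$\|v\|_{C^{1/15}}+\|v\|_{H^{1/3}}\le\delta$$
such that, for the fixed data $(g+v,\theta_0)$, the family $u^\eps$ has no limit as $\eps\to0$, even in the sense of distributions on $\R^2\times(0,\delta)$. The limit points of $(u^\eps,\theta^\eps)$ form a connected set of continuum many global Leray solutions of \eqref{main}, all with these data.
\end{theorem}

\begin{remark}
(i) The velocities $g+v$ are dense among the divergence free fields of $L^2$. Thus uniqueness fails densely, and vanishing horizontal dissipation does not select a solution. On the other hand, the data for which convergence fails form a meagre subset of $L^2$, see Remark \ref{generic}.

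(ii) For $\theta_0=0$, after exchanging the coordinates, \eqref{main} is the equation of \cite{DW}. The existence question there is thus answered positively for bounded data, and the uniqueness question negatively.

(iii) We do not obtain existence for every datum that is only in $L^2$, and we do not treat the question in \cite{LT} about smooth solutions with vertical viscosity alone. The exponents $1/15$ and $1/3$ are not optimized. For comparison, Iftimie \cite{IFT} proved uniqueness for the three-dimensional anisotropic Navier--Stokes equations with more than half a derivative in the inviscid direction.
\end{remark}

Vanishing viscosity does select a solution for shear flow data of the Euler equations, see Bardos--Titi--Wiedemann \cite{BTW}. Failure of selection was shown for passive scalars by Colombo--Crippa--Sorella \cite{CCS}. For the forced Euler equations with perturbed data, see Albritton--Colombo--Mescolini \cite{ACM}. Non-unique Leray solutions of the isotropic three-dimensional Navier--Stokes equations were constructed with a force by Albritton--Bru\'e--Colombo \cite{ABC}, and without one by Hou--Wang--Yang \cite{HWY} and Hou--Qin--Song--Zhang \cite{HQSZ}.

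To prove Theorem \ref{thm1}, we adapt the $\sqrt{r\log r}$ estimate of Cao--Wu \cite{CW} for $\|u_2\|_r$ to bounded data. We then show that the energy $e(t)$ lost in a weak limit satisfies an integrated form of
$$e'\le Ce\log(1/e)\log\log(1/e),\qquad e(0)=0,$$
and hence vanishes. This is a counterpart at zero of the logarithmic Gronwall inequality of \cite{LT}. As in \cite{DW}, a DiPerna--Lions commutator gives the energy balance of the limit.

The mechanism behind Theorem \ref{thm2} is as follows. A vertical shear wave of amplitude $a$, horizontal frequency $k$ and height $\ell$ lives for a time $\ell^2$. A weak horizontal flow tilts it and changes its rate of decay. This changes the mean of $u_2^2$, which drives a new horizontal flow. The strength of the loop is $a^2k\ell^3$. We superpose waves with
$$\ell=2^{-n},\qquad a\sim\ell^{1/4},\qquad k\sim\ell^{-7/2},$$
arranged so that their unperturbed stress is almost a pressure. The horizontal velocity then nearly solves a scale invariant Volterra equation, which we make unstable at $t=0$. Horizontal viscosity destroys the waves below a scale that depends on $\eps$. Small perturbations of alternating sign, planted at a sparse sequence of scales, are therefore activated one after another as $\eps\to0$.

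The passage from self-similar instability to non-uniqueness is due to Jia--\v Sver\'ak \cite{JS} and Vishik \cite{VIS}; from \cite{JS} we also take the idea of making the instability barely supercritical. Transfer from high to low frequencies through the Reynolds stress was exploited by Bourgain--Pavlovi\'c \cite{BP} and Coiculescu--Palasek \cite{CP}.

The letter $C$ stands for a positive constant that can change from one formula to the next. Section \ref{sec2} collects some preliminaries. Theorem \ref{thm1} is proved in section \ref{sec3}, the linear instability is constructed in section \ref{sec4}, and Theorem \ref{thm2} is proved in section \ref{sec5}.

\section{Preliminaries}\label{sec2}

We use the elementary inequalities
\begin{equation}\label{aniso}
\begin{gathered}
\|f\|_{L^\infty_xL^2_y}^2\le2\|f\|_2\|\partial_xf\|_2,\qquad
\|f\|_{L^2_xL^\infty_y}^2\le2\|f\|_2\|\partial_yf\|_2,\\
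\|fh\|_2\le\|f\|_{L^\infty_xL^2_y}\|h\|_{L^2_xL^\infty_y},
\end{gathered}
\end{equation}
and the classical theory for full dissipation.

\begin{lemma}[See \cite{CD,TEM}]\label{classical}
For $L^2$ data and $\eps\in(0,1]$, problem \eqref{visc} has a unique solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$, for every $T$. It satisfies the energy equality and $\|\theta^\eps(t)\|_r\le\|\theta_0\|_r$ for $2\le r\le\infty$. It depends continuously, in $C([0,T];L^2)$, on $\eps$ and on the data. If the data are in $H^\infty=\bigcap_mH^m$, then it is smooth with values in $H^\infty$.
\end{lemma}

From now on $\ell=\sqrt t$, $\ell_n=2^{-n}$, and $F^{(n)}(z,t)=F(z/\ell_n,t/\ell_n^2)$. Sums over scales are estimated by
\begin{equation}\label{sum}
\sum_{n\in\mathbb Z}\ell_n^{-b}e^{-ct/\ell_n^2}\le C\ell^{-b},\qquad b,c>0 .
\end{equation}
For a function $\phi(t)\ge0$ and $T\in(0,\infty]$, set
$$[\phi]_{\sigma,T}=\sup_{0<t\le T}t^{-\sigma/2}\Big(\int_{t/4}^t\phi(s)^2\frac{ds}s\Big)^{1/2}.$$
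When $T$ is understood, we write $\phi\prec\sigma$, and say that $\phi$ has \emph{order} $\sigma$, if $[\phi]_{\sigma,T}\le C$. This is an averaged form of $\phi\le C\ell^\sigma$. If $\phi\prec\sigma$ and $\sigma>-2$, then $\int_0^t\phi\,ds\le C\ell^{\sigma+2}$. The substitution $s=rt$ and the Minkowski inequality give
\begin{equation}\label{beta}
\Big[\int_0^t(t-s)^{-b}(t/s)^a\phi(s)ds\Big]_{\sigma+2-2b,T}\le[\phi]_{\sigma,T}\int_0^1(1-r)^{-b}r^{\sigma/2-a}dr .
\end{equation}

For $0\le\eps\le1$, define
\begin{gather*}
S_\eps(t)=e^{t(\eps\partial_x^2+\partial_y^2)},\qquad H_\eps f(t)=\int_0^tS_\eps(t-s)f(s)ds,\\
\cR=\partial_x\partial_y^2\Delta^{-1},\qquad\cR'=\partial_y^3\Delta^{-1}.
\end{gather*}

\begin{lemma}\label{mult}
For $\tau>0$,
\begin{gather*}
\|S_\eps(\tau)\cR f\|_2+\|S_\eps(\tau)\cR'f\|_2\le C\min\{\tau^{-1/2}\|f\|_2,\ \tau^{-3/4}\|f\|_{L^1_xL^2_y}\},\\
\|(S_\eps(\tau)-S_0(\tau))\cR f\|_2\le C\sqrt\eps\,\tau^{-1/2}\|f\|_2 .
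\end{gather*}
\end{lemma}

\begin{proof}
The symbols of $\cR$ and $\cR'$ are bounded by $\xi_2^2/|\xi|\le|\xi_2|$, and $\int\xi_2^4|\xi|^{-2}d\xi_1=\pi|\xi_2|^3$. The first line follows from the Plancherel theorem and the Minkowski inequality in $x$ (compare the directional Riesz estimate of \cite{DW}). For the second, use $1-e^{-\eps\tau\xi_1^2}\le\sqrt{\eps\tau}\,|\xi_1|$.
\end{proof}

For $t\le1$ we need two weights. With $\langle z\rangle=(1+|z|^2)^{1/2}$, let
$$d=(|z|^2+t)^{1/2},\qquad\rho=\langle z/\ell^{7/8}\rangle^{-3/4},\qquad\|f\|_\rho=\|\rho f\|_2 .$$
Then
\begin{equation}\label{rho}
\rho\le C\ell^{21/32}d^{-3/4},\qquad\|f\|_\rho\le\|f\|_2,\qquad\|f\|_\rho\le C\ell^{5/8}\|f\|_{L^2\cap L^\infty}.
\end{equation}
Since $\rho^2$ is a dilate of the $A_2$ weight $\langle z\rangle^{-3/2}$, the Riesz transforms are bounded for $\|\cdot\|_\rho$, uniformly in $t$, see Stein \cite[Chapter V]{ST}.

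\begin{lemma}\label{duh}
Let $T\le1$, $\sigma>-4/3$ and $m\in\{0,1\}$. The following hold uniformly in $\eps$.
\begin{enumerate}
\item[(i)] If $\|f\|\prec\sigma$, then $\|\partial_y^mH_\eps f\|\prec\sigma+2-m$. Here $\|\cdot\|$ is any one of $\|\cdot\|_2$, $\|\cdot\|_\rho$, $\|\cdot\|_{L^1_xL^2_y}$.
\item[(ii)] If $\|\rho f\|_{L^p_xL^1_y}\prec\sigma$, $p\in\{1,2\}$, then $\|\rho\,\partial_y^mH_\eps f\|_{L^p_xL^2_y}\prec\sigma+\frac32-m$.
\item[(iii)] $|H_\eps(d^bf)|\le Cd^b\int_0^tS_\eps(2(t-s))|f(s)|ds$ for $0\le b\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau=t-s$ and $N=1+|z-z'|/\sqrt\tau$. Then
$$\rho(z,t)\le C(t/s)^{1/3}N\rho(z',s),\qquad d(z',s)\le CNd(z,t).$$
The kernel of $\partial_y^mS_\eps(\tau)$, multiplied by $N^4$, is bounded by $C\tau^{-m/2}$ times that of $S_\eps(2\tau)$. Apply the Young inequality and \eqref{beta}.
\end{proof}

\section{Global existence: bounded initial data}\label{sec3}

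In this section we prove Theorem \ref{thm1}. Constants depend only on $T$ and $\|(u_0,\theta_0)\|_{L^2\cap L^\infty}$. We write $U=(u,\theta)$. The energy equality gives
\begin{equation}\label{energy}
\sup_{t\le T}\|U^\eps\|_2^2+\int_0^T(\|\partial_yU^\eps\|_2^2+\eps\|\partial_xU^\eps\|_2^2)dt\le C .
\end{equation}
The next proposition follows the strategy of Cao--Wu \cite{CW}. We prove it because we need constants that involve no derivative of the data.

\begin{proposition}\label{tail}
For $t\le T$, $\eps\in(0,1]$ and $\beta\ge2$,
$$\|u^\eps(t)\|_4\le C,\qquad\|\sinh(\beta u_2^\eps(t)/2)\|_2^2\le\exp(C\beta^2\log\beta).$$
\end{proposition}

\begin{proof}
By Lemma \ref{classical} and the Fatou lemma, we may take the data in $H^\infty$. We drop the superscript and write the momentum equation as
$$\partial_tu+(u\cdot\nabla)u+\nabla\pi-\eps\partial_x^2u-\partial_y^2u=F,$$
where
$$\pi=-\Delta^{-1}\dv\dv(u\otimes u)+\partial_y(\Delta-1)^{-1}\theta,\qquad F=\theta e_2+\nabla\partial_y\Delta^{-1}(\Delta-1)^{-1}\theta .$$
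Then $\|F\|_{L^2\cap L^\infty}\le C$. Put $N=\|u\|_4^2$, $D=\||u|\partial_yu\|_2$ and $m^2=\|u\|_2\|\partial_yu\|_2$. Since $\dv\dv(u\otimes u)=2\dv(u_2\partial_yu)$, we have
$$\|\pi\|_2\le C(1+N),\qquad\|\nabla\pi\|_2\le C(1+D).$$
By \eqref{aniso} and $\partial_xu_1=-\partial_yu_2$,
\begin{align*}
\Big|\int\partial_x\pi\,u_1|u|^2\Big|&\le\|\nabla\pi\|_2\|u_1\|_{L^\infty_xL^2_y}\||u|^2\|_{L^2_xL^\infty_y}\le Cm N^{1/2}(1+D)^{3/2},\\
\Big|\int\partial_y\pi\,u_2|u|^2\Big|&\le3D\|\pi\|_{L^\infty_xL^2_y}\|u\|_{L^2_xL^\infty_y}\le Cm(1+N)^{1/2}(1+D)^{3/2}.
\end{align*}
Testing with $|u|^2u$ therefore gives $(N^2)'+D^2\le C(1+m^4)(1+N^2)$. As $m^4$ is integrable by \eqref{energy}, the function $b=1+\|\pi\|_{H^1}$ satisfies
$$\sup_{t\le T}(\|u\|_4+\|\pi\|_2)+\int_0^Tb^2dt\le C.$$

Next let $\phi=\sinh(\beta u_2/2)$, so that $\cosh\beta u_2=1+2\phi^2$. Test the equation of $u_2$ with $\beta\sinh\beta u_2$, integrate the pressure term by parts, and use the Young inequality. This yields
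$$2\frac d{dt}\|\phi\|_2^2+2\|\partial_y\phi\|_2^2\le\frac{\beta^2}2\int\pi^2(1+2\phi^2)+2\beta\int|F|(|\phi|+\phi^2).$$
Split $\pi=\pi'+\pi''$, with $\pi'$ carrying the frequencies $|\xi|\le\beta^2b$. Using $\|\pi\|_2\le C$ on $|\xi|\le b$, and $\|\nabla\pi\|_2\le b$ on $b\le|\xi|\le\beta^2b$, we get $\|\pi'\|_\infty^2\le Cb^2\log\beta$. Also $\|\pi''\|_2\le\beta^{-2}$, so \eqref{aniso} gives
$$\beta^2\|\pi''\phi\|_2^2\le Cb\|\phi\|_2\|\partial_y\phi\|_2 .$$
Hence $\frac d{dt}\|\phi\|_2^2\le Cb^2\beta^2\log\beta\,(1+\|\phi\|_2^2)$. Since $\|\phi(0)\|_2\le Ce^{C\beta}$, the Gronwall inequality completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Let $U^n=U^{\eps_n}$. By \eqref{energy} and Proposition \ref{tail}, $U^n$ is bounded in $L^\infty(0,T;L^2\cap L^4)$, and $\partial_tU^n$ is bounded in $L^2(0,T;H^{-1})$. Pass to a subsequence such that $W^n=U^n-U$ tends to zero weakly in $L^2(\R^2)$, uniformly in $t$, and
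$$\partial_yW^n\rightharpoonup0,\qquad W_2^nW^n\rightharpoonup\mathcal D\qquad\text{in }L^2(\R^2\times(0,T)).$$
The gradient $\nabla u_1^n=(-\partial_yu_2^n,\partial_yu_1^n)$ is bounded in $L^2(\R^2\times(0,T))$. By the Aubin--Lions lemma, $W_1^n\to0$ in $L^2_{\rm loc}$. Thus $\mathcal D_1=0$, and
\begin{equation}\label{lim}
\partial_tU+\partial_x(u_1U)+\partial_y(u_2U+\mathcal D)+(\nabla p,0)-\partial_y^2U=(0,\theta,0).
\end{equation}

Denote mollification in $x$ by a subscript $\eta$. Then $U_\eta\in L^2(0,T;H^1)$ and $\partial_tU_\eta\in L^2(0,T;H^{-1})$, so we can test the mollified equation with $U_\eta$. Since $\partial_xu_1\in L^2$ and $U\in L^4$, the commutator lemma of DiPerna--Lions \cite[Lemma II.1]{DL} shows that
$$\partial_x[(u_1U)_\eta-u_1U_\eta]\to0\quad\text{in }L^{4/3}(\R^2\times(0,T)).$$
The two transport terms therefore tend to $\frac12\iint(\partial_xu_1+\partial_yu_2)|U|^2=0$. We conclude that $U$ satisfies \eqref{ee} with the additional term $\int_0^t\!\int\mathcal D\cdot\partial_yU$ on the right. In particular $\|U(t)\|_2$ is continuous, and so $U\in C([0,T];L^2)$. Subtracting this identity from the energy equality of $U^n$, we obtain
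\begin{multline}\label{rel}
\frac12\|W^n(t)\|_2^2+\int_0^t(\|\partial_yW^n\|_2^2+\eps_n\|\partial_xU^n\|_2^2)ds\\
=\int_0^t\!\!\int W_2^n\big(W_3^n-W_2^n\partial_yu_2-W_3^n\partial_y\theta\big)dzds+o(1),
\end{multline}
uniformly in $t$. Integrate by parts in $y$ and recall that $\theta$ is bounded. The right-hand side is then at most
\begin{equation}\label{rel2}
\frac12\int_0^t\|\partial_yW^n\|_2^2ds+C\int_0^t\!\!\int(1+u_2^2)|W^n|^2dzds+o(1).
\end{equation}

By convexity, the bounds of Proposition \ref{tail} hold for the weak limit $u$. For $M\ge1$ they give
$$\int_{\{|u_2|>M\}}u_2^4\,dz\le C\exp(-\beta M/2+C\beta^2\log\beta).$$
Given $\Lambda\ge3$, define $\beta$ by $\Lambda=\beta^2\log\beta$, and let $M$ be a large fixed multiple of $\beta\log\beta$. Then $M^2\le C\Lambda\log\Lambda$, and the last integral is at most $Ce^{-2\Lambda}$. Since $\|W^n\|_4\le C$,
\begin{equation}\label{rel3}
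\int(1+u_2^2)|W^n|^2dz\le C\varpi(\|W^n\|_2^2),\qquad\varpi(r)=\inf_{\Lambda\ge3}(r\Lambda\log\Lambda+e^{-\Lambda}).
\end{equation}
Hence $e(t)=\limsup_n\sup_{s\le t}\|W^n(s)\|_2^2$ satisfies $e(t)\le C\int_0^t\varpi(e(s))ds$. The function $\varpi$ is continuous and nondecreasing, and
$$\varpi(r)\le2r\log(1/r)\log\log(1/r)$$
for small $r$. So $\int_0dr/\varpi(r)=\infty$, and the Osgood lemma gives $e\equiv0$. Consequently $\mathcal D=0$, and $U$ is a Leray solution. By \eqref{rel}--\eqref{rel3}, the horizontal dissipation tends to zero. A diagonal argument in $T$ ends the proof, since the sequence $\eps_n$ was arbitrary.
\end{proof}

\begin{remark}\label{generic}
The family $U^\eps$ converges for a residual set of $L^2$ data, by the argument that Lions \cite[Chapter 4]{PLL} used for the Euler equations. Indeed, let $U\in C([0,\infty);H^2)$ be the solution of \eqref{main} given by \cite[Theorem 1.1]{CW} for an $H^2$ datum, and let $U^\eps$ have an arbitrary $L^2$ datum. By \eqref{aniso},
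$$\frac d{dt}\|U^\eps-U\|_2^2\le C_{U,T}(\|U^\eps-U\|_2^2+\eps),\qquad t\le T.$$
Thus, for each $j\in\mathbb N$, the set of data with $\limsup_{\eps,\eps'\to0}\|U^\eps-U^{\eps'}\|_{C([0,j];L^2)}<1/j$ has dense interior.
\end{remark}

\section{Instability: the linear problem}\label{sec4}

In this section we construct the unstable operator and the perturbations that excite it. We fix
$$\lambda=\tfrac1{100},\qquad\sigma_0=\tfrac52+\lambda,\qquad\sigma_*=\tfrac52+\tfrac32\lambda,\qquad\sigma_1=\tfrac52+2\lambda .$$
For a function $f(z,t)$, we abbreviate $[\|f\|_2]_{\sigma,T}$ to $[f]_{\sigma,T}$.

A \emph{profile} is a function $A(y,t)=\int e^{\ii\beta y-\beta^2t}\hat A(\beta)d\beta$ with $\hat A\in C_c^\infty(\{|\beta|>1\})$. It satisfies $|\partial_y^qA|\le C_{q,N}e^{-t}\langle y\rangle^{-N}$ for all $q,N$. Given a Schwartz function $c(x)$ and profiles $A,B$, possibly complex, define
\begin{equation}\label{defK}
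\begin{gathered}
E_n[f]=\ell_n^{-3}c^{(n)}\big\{A^{(n)}H_0(B^{(n)}f)-B^{(n)}H_0(A^{(n)}f)\big\},\\
\K f=H_0\cR\sum_{n\in\mathbb Z}E_n[f].
\end{gathered}
\end{equation}
We use the same letters for finite sums of such operators. We shall see that $E_n[f]$ is the change in the stress of the waves of height $\ell_n$ caused by a horizontal velocity $f$. Clearly
\begin{equation}\label{En}
\|E_n[f](t)\|_2\le C\ell_n^{-3}e^{-t/\ell_n^2}\int_0^t\|f\|_2ds .
\end{equation}
By Lemma \ref{mult} and \eqref{sum},
\begin{equation}\label{Kker}
\|\K f(t)\|_2\le C\int_0^t(t-s)^{-1/2}s^{-3/2}\int_0^s\|f(s')\|_2ds'ds\le C\int_0^t\frac{\|f(s)\|_2}{\sqrt{ts}}ds .
\end{equation}
The first inequality and \eqref{beta} give
\begin{equation}\label{Knorm}
[\K f]_{\sigma,T}\le C(1+\sigma)^{-3/2}[f]_{\sigma,T},\qquad\sigma\ge0 .
\end{equation}

Let $\mathcal H=L^2((1,4],dt/t;L^2(\R^2))$. We identify $f$ with the sequence of its blocks $f_j(z,t)=2^jf(2^jz,4^jt)\in\mathcal H$, $j\in\mathbb Z$. Then $[f]_{\sigma,\infty}$ is equivalent to $\sup_j2^{-j\sigma}\|f_j\|$. Since $\K$ commutes with $f\mapsto f^{(1)}$,
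$$(\K f)_j=\sum_{m\ge0}K_mf_{j-m},\qquad\|K_m\|\le C .$$

Each $K_m$ is compact. Indeed, $S_0(\tau)\cR$ has a square integrable symbol for $\tau>0$. Its composition with multiplication by $c^{(n)}A^{(n)}$ or $c^{(n)}B^{(n)}$ is therefore a Hilbert--Schmidt operator on $L^2(\R^2)$. The sum over $n$ and the integral in $s$ in \eqref{Kker} converge in operator norm. So $K_m$ is an integral operator in time with a bounded kernel whose values are compact operators, and it is compact.

It follows that $K(\zeta)=\sum_m\zeta^mK_m$ is a holomorphic family of compact operators in $|\zeta|<1$. If $f_j=\zeta^{-j}\phi$, then $(\K f)_j=\zeta^{-j}K(\zeta)\phi$. Also, $I-K(0)$ is invertible, by \eqref{Knorm} with $T=4$ and large $\sigma$. By the analytic Fredholm theorem, $I-K(\zeta)$ is invertible off a discrete set of \emph{singular points}. Define
$$\Sigma(\K)=\max\big(\{1\}\cup\{\log_2|\zeta|^{-1}:\zeta\text{ is singular}\}\big).$$

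\begin{proposition}\label{unst}
There are real triples $(c_i,A_i,B_i)$, $1\le i\le4$, with $c_i\in C_c^\infty(\R\setminus\{0\})$, such that the sum $\K$ of the corresponding operators has $\Sigma(\K)=\sigma_*$.
\end{proposition}

\begin{proof}
\emph{Step 1: a complex triple.} Take nonnegative smooth $\hat c,\hat A,\hat B$, compactly supported in $(-6,-4)$, $(-\frac52,-\frac32)$, $(-\frac72,-\frac52)$, and positive at $-5,-2,-3$, respectively. Let $\Pi_+$ be the Fourier projection to the first quadrant. All multiplications in \eqref{defK} lower the frequencies, so $\Pi_+\K=\Pi_+\K\Pi_+$.

Consider a frequency $\xi$ of $f(s')$ in that quadrant, and frequencies $\alpha$ of $A^{(n)}$ and $\beta$ of $B^{(n)}$. At time $s=s'+\tau$, the braces in \eqref{defK} produce the factor
$$e^{-(\alpha^2+\beta^2)s-\xi_2^2\tau}\big(e^{-2\beta\xi_2\tau}-e^{-2\alpha\xi_2\tau}\big),$$
which is positive because $\beta<\alpha$. The symbol of $-\ii\cR$ is $\xi_1\xi_2^2/|\xi|^2$. Hence $-\ii\Pi_+\K$ has a nonnegative kernel in Fourier variables.

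Let $\hat f(\xi,t)=t^2\mathbf 1_{[1,2]^2}(\sqrt t\,\xi)$, so that $f_j=8^jf_0$. If $1\le t\le4$ and $\sqrt t\,\xi\in[1,2]^2$, then $\frac14(\xi+(5,5))\in[\frac{11}8,\frac74]^2$. Keeping only $n=0$ and $s'$ near $\frac1{16}$, we find $c_0>0$ such that the Fourier transform of $-\ii\Pi_+\K f$ is at least $c_0\hat f$. By iteration, $\|K(\frac18)^mf_0\|\ge c_0^m\|f_0\|$. Thus $K(\frac18)$ has a nonzero eigenvalue.

The $L^1_xL^2_y$ estimate of Lemma \ref{mult} gives
$$\|\K f(t)\|_2\le C\|c\|_{L^2(\R)}\int_0^t(t-s)^{-3/4}s^{-5/4}\int_0^s\|f(s')\|_2ds'ds .$$
So $K(\frac18)$ depends continuously on $c\in L^2(\R)$. A nonzero eigenvalue of a compact operator persists under small perturbations, so we may replace $c$ by a function in $C_c^\infty(\R\setminus\{0\})$. After dividing $c$ by the eigenvalue, we have $\Sigma\ge3$.

\emph{Step 2: dependence on parameters.} Write the operator just obtained as $\K^1+\ii\K^2$, with real $\K^1,\K^2$. For $\gamma\in\mathbb C^2$, let $\K_\gamma=\gamma_1\K^1+\gamma_2\K^2$ and $\Sigma(\gamma)=\Sigma(\K_\gamma)$. A singular point with $|\zeta|=2^{-\sigma}$ gives a solution of $f=\K_\gamma f$ with $0<[f]_{\sigma,\infty}<\infty$. Hence, by \eqref{Knorm},
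\begin{equation}\label{growth}
\Sigma(\gamma)\le C(1+|\gamma|)^{2/3}.
\end{equation}

We claim that $\Sigma$ is continuous and plurisubharmonic. Fix $\gamma^0$, and choose $r\in(\frac12,1)$ so that $|\zeta|=r$ contains no singular point for $\gamma^0$. Choose a finite rank orthogonal projection $\Pi$ such that $L=(I-\Pi)K_\gamma(\zeta)$ has norm at most $\frac12$ for $|\zeta|\le r$ and $\gamma$ near $\gamma^0$. The singular points in this disc are the zeros of the holomorphic function
$$\det\big(I-\Pi K_\gamma(\zeta)(I-L)^{-1}\Pi\big).$$
None of them is $0$, and for $\gamma$ near $\gamma^0$ none lies on $|\zeta|=r$. By the argument principle, their reciprocals are the roots of a monic polynomial with coefficients holomorphic in $\gamma$. The largest modulus of a root is continuous. It is the spectral radius of the companion matrix, so its logarithm is plurisubharmonic (Vesentini \cite{VES}). This proves the claim.

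\emph{Step 3: real parameters.} Suppose that $\Sigma\le\sigma_*$ on $\R^2$. The exponent in \eqref{growth} is less than one. We may therefore apply the Phragm\'en--Lindel\"of principle in the upper and lower half planes, first in $\gamma_1$ and then in $\gamma_2$. This gives $\Sigma\le\sigma_*$ on $\mathbb C^2$, contradicting $\Sigma(1,\ii)\ge3$. As $\Sigma(0)=1$, continuity yields a real $\gamma$ with $\Sigma(\gamma)=\sigma_*$. Expanding $A$ and $B$ into real and imaginary parts, we write $\K_\gamma$ as a sum over four real triples.
\end{proof}

We fix this $\K$. The Taylor series of $(I-K(\zeta))^{-1}$ converges for $|\zeta|<2^{-\sigma_*}$, and convolution with its coefficients inverts $I-\K$. The value of the inverse at time $t$ involves only earlier times. Therefore, for $\sigma>\sigma_*$ and uniformly in $T\le\infty$, the operator $I-\K$ is invertible on $\{[f]_{\sigma,T}<\infty\}$, and
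\begin{equation}\label{res}
[f]_{\sigma,T}\le C_\sigma[f-\K f]_{\sigma,T}.
\end{equation}

Call $\Phi$ a \emph{seed} if
$$\Phi(z,t)=\sum_{i=5}^8c_i(x)A_i(y,t)^2,\qquad\Phi(\cdot,0)=0,$$
with real $c_i\in C_c^\infty(\R\setminus\{0\})$ and real profiles $A_i$. Then $\|\Phi(t)\|_2\le Cte^{-t}$. For a finitely supported real sequence $\alpha=(\alpha_n)$, set
\begin{equation}\label{falpha}
\Phi_n=\ell_n^{1/2}\Phi^{(n)},\qquad f_\alpha=(I-\K)^{-1}H_0\cR\sum_n\alpha_n\Phi_n,\qquad[f_\alpha]_{11/4,\infty}<\infty .
\end{equation}

\begin{proposition}\label{seed}
There exist a seed $\Phi$, integers $0<n_1<n_2<\cdots$, numbers $0<\eta_p\le\ell_{n_p}^\lambda$, and a function $f^*$, such that $f^p=\eta_p(I-\K)^{-1}H_0\cR\Phi_{n_p}$ satisfies
$$[f^p-f^*]_{\sigma_0,1}\le2^{-p-4},\qquad[f^*]_{\sigma_0,1}\le9,\qquad\int_{1/4}^1\|f^*\|_2^2\frac{dt}t=1.$$
\end{proposition}

\begin{proof}
Let $\zeta_0$ be a singular point with $|\zeta_0|=2^{-\sigma_*}$. Let $\Lambda_0\ne0$ be a bounded functional on $\mathcal H$ that vanishes on the range of $I-K(\zeta_0)$. Consider the Hilbert space of functions $F$ with $\int_0^\infty(1+t^{-7/4})\|F\|_2^2\,dt/t<\infty$. For such $F$, the norm $[H_0\cR F]_{\sigma,\infty}$ is finite for $\sigma=1$ and $\sigma=\frac{11}4$. Since $1<\sigma_*<\frac{11}4$,
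$$\Lambda(F)=\sum_{j\in\mathbb Z}\zeta_0^j\Lambda_0\big((H_0\cR F)_j\big)$$
is a bounded functional, which we write as $\iint YF\,dzdt$. It is not zero: if $\phi\in\mathcal H$ is extended by zero and $F=\sum_nE_n[\phi]$, then $\Lambda(F)=\Lambda_0(K(\zeta_0)\phi)=\Lambda_0(\phi)$.

We show that $\Lambda(\Phi)\ne0$ for some seed. Take a real $c\in C_c^\infty(\R\setminus\{0\})$, a complex $h\in C_c^\infty(-R,R)$, and $\beta,\beta'>R+1$. Let $\A_\beta$ be the profile with Fourier transform $h(\cdot-\beta)$. Then $c(|\A_\beta|^2-|\A_{\beta'}|^2)$ is a seed, on which $\Lambda$ equals
$$\iint h(\xi)\overline{h(\xi')}\int_0^\infty Y_c(\xi-\xi',t)\big(e^{-\tau_\beta t}-e^{-\tau_{\beta'}t}\big)dt\,d\xi d\xi' .$$
Here $\tau_\beta=(\xi+\beta)^2+(\xi'+\beta)^2$ and $Y_c(\eta,t)=\int Yc\,e^{\ii\eta y}dz$. Note that $te^{-t}Y_c\in L^1_tL^2_\eta$. If all these numbers vanish, then by polarization the inner integral vanishes for almost every $(\xi,\xi')$ and all large $\beta,\beta'$. Differentiating in $\beta$, we see that the Laplace transform of $tY_c(\eta,t)$ vanishes on a half line, for almost every $\eta$. So $Y_c=0$ for each $c$, and $Y=0$, a contradiction.

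Fix a seed with $\Lambda(\Phi)\ne0$. Let $f=(I-\K)^{-1}H_0\cR\Phi$, and fix $\sigma'\in(\sigma_0,\sigma_*)$. The sequence $2^{-j\sigma'}\|f_j\|$ tends to zero as $j\to-\infty$. It is unbounded, since otherwise $\sum\zeta_0^jf_j$ would converge, and we would have
$$\Lambda(\Phi)=\Lambda_0\Big((I-K(\zeta_0))\sum_j\zeta_0^jf_j\Big)=0 .$$
Choose indices $j_p\to\infty$ at which this sequence exceeds all its earlier terms. Put $n_p=j_p+1$ and $\eta_p=\ell_{n_p}^{-5/2}/\|f_{j_p}\|$. Then $\eta_p\ell_{n_p}^{-\lambda}\to0$. By scaling, $f^p=\eta_p\ell_{n_p}^{3/2}f^{(n_p)}$, so its blocks satisfy
$$f^p_{-1-i}=f_{j_p-i}/\|f_{j_p}\|,\qquad\|f^p_{-1-i}\|\le2^{-i\sigma'}\quad(i\ge0),\qquad\|f^p_{-1}\|=1 .$$
In particular $[f^p]_{\sigma_0,1}\le2^{\sigma_0+1/2}\le9$. For fixed $j<0$, we have $f^p_j=\sum_mK_mf^p_{j-m}+o(1)$ as $p\to\infty$, because the blocks of the source are $O(2^{j_p}/\|f_{j_p}\|)$. The series converges uniformly in $p$, and each $K_m$ is compact. So a subsequence converges in every block. Since $\sigma'>\sigma_0$, it converges in $[\cdot]_{\sigma_0,1}$. A further subsequence has the required properties.
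\end{proof}

Finally, we include the horizontal viscosity. Fix an integer $n_0\ge0$, and set
$$k_n=\ell_n^{-7/2},\qquad m_n(t)=\mathbf 1_{\{n_0\le n\le N\}}e^{-2\eps k_n^2t},\qquad\K_{\eps,N}f=H_\eps\cR\sum_nm_nE_n[f].$$
We always take $N$ so large that $\ell_N^5\le\eps$. Then $1-m_n\le2\eps t\ell_n^{-7}+\eps\ell_n^{-5}$ for $n\ge n_0$. With $t_\eps=\eps^{2/5}$, we have
\begin{gather}
\sum_nm_n\ell_n^{-3}\le C(\eps t)^{-3/7}=Ct^{-3/2}(t/t_\eps)^{15/14},\label{early}\\
\sum_n(1-m_n)\ell_n^{-3}e^{-t/\ell_n^2}\le C+Ct^{-3/2}\min\{1,(t_\eps/t)^{5/2}\}.\label{late}
\end{gather}

\begin{proposition}\label{vres}
For small $T$ and $\eps$, every $f$ with $[\|f\|_\rho]_{\sigma_1,T}<\infty$ satisfies
$$[\|f\|_\rho]_{\sigma_1,T}\le C[\|f-\K_{\eps,N}f\|_\rho]_{\sigma_1,T},$$
with $C$ independent of $T,\eps,N$.
\end{proposition}

\begin{proof}
Let $F=f-\K_{\eps,N}f$. We first prove the estimate without the weight. Fix a large $R$. By \eqref{early}, $\K_{\eps,N}$ has norm at most $\frac12$ on the time interval $(0,t_\eps/R]$. It also satisfies \eqref{Kker}. The Gronwall inequality on $[t_\eps/R,Rt_\eps]$ therefore gives
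$$[f]_{\sigma_1,T'}\le C_R[F]_{\sigma_1,T'},\qquad T'=\min\{T,Rt_\eps\}.$$
Split the outer time integral in $(\K_{\eps,N}-\K)f$ at $T'$. By \eqref{late} and Lemma \ref{mult},
$$[(\K_{\eps,N}-\K)f]_{\sigma_1,T}\le C[f]_{\sigma_1,T'}+C(R^{-5/2}+T^{3/2}+\sqrt\eps)[f]_{\sigma_1,T}.$$
Insert this in \eqref{res}, and absorb the last term by taking $R$ large and $T,\eps$ small.

Because $c^{(n)}$ commutes with $H_0$, estimate \eqref{En} remains true with $\|f(s)\|_2$ replaced by $(1+\ell_n/\sqrt s)\|f(s)\|_\rho$. Hence $[\K_{\eps,N}f]_{\sigma_1,T}\le C[\|f\|_\rho]_{\sigma_1,T}$. Apply the unweighted estimate to $f'=\K_{\eps,N}f$, which solves $f'-\K_{\eps,N}f'=\K_{\eps,N}F$, and use $f=F+f'$.
\end{proof}

\section{Non-selection: H\"older initial data}\label{sec5}

In this section we prove Theorem \ref{thm2}. We first define the initial velocity, using the triples of Proposition \ref{unst} and the seed of Proposition \ref{seed}.

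Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$, with $\chi=1$ on $[-1,1]$, and let
$$\omega_n(x)=\chi(x/\ell_n^{7/8})-\chi(x/\ell_n^{11/8}).$$
Take $n_0$ so large that $12\ell_{n_0}^{1/4}\le1$, and that $\omega_n=1$ on the supports of all $c_i^{(n)}$ for $n\ge n_0$. Let $\alpha=(\alpha_n)_{n\ge n_0}$ be a real sequence with $|\alpha_n|\le\ell_n^\lambda$, and let $M=1+2\max_i\|c_i\|_\infty$. For each level $n\ge n_0$, consider the twelve pairs
\begin{gather*}
(\A,h)=\big(A_i\pm\ii B_i,\ \tfrac12(M\pm c_i)\big),\quad1\le i\le4,\\
(\A,h)=(A_i,\ M+2\alpha_nc_i),\quad5\le i\le8 .
\end{gather*}
Assign to them the frequencies $\mu=k_n+r\ell_n^{-13/4}$, $r=1,\dots,12$, and put $b=\omega_n\sqrt{h^{(n)}}$. Summing over all levels and pairs, define
\begin{equation}\label{datum}
v[\alpha]=(-\partial_y,\partial_x)\sum\ell_n^{1/4}\mu^{-1}b(x)\operatorname{Im}\big(\A^{(n)}(y,0)e^{\ii\mu x}\big).
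\end{equation}
A term of level $n$ is $O(\ell_n^{1/4})$ in $L^\infty$ and $O(\ell_n^{19/16})$ in $L^2$, and a derivative costs a factor $Ck_n$. Since $\frac14>\frac7{30}$ and $\frac{19}{16}>\frac76$, we can fix $n_0$ so that
$$\|v[\alpha]\|_{C^{1/15}}+\|v[\alpha]\|_{H^{1/3}}\le\delta\quad\text{for all such }\alpha.$$

We first work with smooth solutions. Let $v^N$ be the part of \eqref{datum} with $n\le N$, and let $\theta_0^N$ be mollifications of $\theta_0$ converging to it in $L^2$. Let $(u,\theta)$ solve \eqref{visc} with data $(g+v^N,\theta_0^N)$. Write
$$u=\bar u+w,\qquad\bar u=S_\eps(t)(g+v^N),\qquad G=S_\eps(t)g,\qquad V=\bar u_2-G_2 .$$
Below, $H=H_\eps$ and $t\le1$. Constants are independent of $\eps$, $N$, $\alpha$ and the length of the time interval.

We expand
\begin{equation}\label{V}
V=\sum_ja_je^{\ii\mu_jx},\qquad\partial_xV=\sum_ja_j'e^{\ii\mu_jx},\qquad a_j'=\ii\mu_ja_j+\partial_xa_j .
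\end{equation}
Each term of \eqref{datum} contributes two indices $j,\bar\jmath$, with $\mu_j=-\mu_{\bar\jmath}=\mu$ and
$$a_j=\overline{a_{\bar\jmath}}=\tfrac12\ell_n^{1/4}\beta_j\A^{(n)},\qquad\beta_j=e^{\eps t(\partial_x+\ii\mu)^2}(b-\ii b'/\mu).$$
If $j,l$ have levels $n,n'$ and $l\ne\bar\jmath$, then
\begin{equation}\label{nonres}
|\mu_j+\mu_l|\ge\min\{\ell_n,\ell_{n'}\}^{-13/4}.
\end{equation}
For $\mu_j>0$, put $a_j^0=\frac12\ell_n^{1/4}e^{-\eps k_n^2t}b\A^{(n)}$. Define also the envelope
$$\Gamma_n=e^{-t/(2\ell_n^2)}\langle x/\ell_n^{7/8}\rangle^{-12}\langle y/\ell_n\rangle^{-12}.$$

\begin{lemma}\label{back}
If $j$ has level $n$ and $\mu_j>0$, then
\begin{gather}
|\partial_x^p\partial_y^qa_j|\le C\ell_n^{1/4-11p/8-q}\,\Gamma_n,\qquad p,q\le2,\label{b1}\\
\|\beta_j-e^{-\eps k_n^2t}b\|_\infty\le C\ell_n^{1/4},\qquad|a_j-a_j^0|+k_n^{-1}|a_j'-\ii k_na_j^0|\le C\ell_n^{3/8}\Gamma_n^{1/2}.\label{b2}
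\end{gather}
Moreover,
\begin{gather}
\|(\bar u,\nabla G,\partial_y\bar u_1)\|_{L^2\cap L^\infty}+\|\partial_yV\|_2+\ell^{3/4}\|\partial_yV\|_\infty\le C,\label{b3}\\
|\bar u_1|+|G|\le Cd^2,\qquad\rho(|\bar u_1|+|G|)\le C\ell^{5/8},\label{b4}\\
\ell^{13/4}\|\rho^{-1}\partial_xV\|_\infty+\ell^{3/2}\|d^2\partial_xV\|_\infty+\|d^4\partial_xV\|_2\le C,\label{b5}\\
\|\Gamma_n^{1/2}d^2\|_2\le C\ell_n^{43/16},\qquad\|\Gamma_n^{1/2}u_1\|_2\le C(1+\ell_n/\ell)\|w_1\|_\rho+C\ell_n^{43/16}.\label{b6}
\end{gather}
\end{lemma}

\begin{proof}
The function $b$ is supported in $\ell_n^{11/8}\le|x|\le2\ell_n^{7/8}$, and $|\partial_x^pb|\le C\ell_n^{-11p/8}$. The kernel of $e^{\eps t(\partial_x+\ii\mu)^2}$ has the modulus of a Gaussian of variance $2\eps t\le2t$. Powers of $t/\ell_n^2$ are absorbed by the decay of $\A^{(n)}$. This gives \eqref{b1}.

For $\tau\ge0$, $k>0$ and real $\xi$,
\begin{equation}\label{symbol}
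|e^{-\tau\xi^2}-e^{-\tau k^2}|\le C|\xi-k|/k .
\end{equation}
Now $b$ is a constant multiple of $\omega_n$ plus a bump function at scale $\ell_n$. Hence $\|\hat b\|_{L^1}\le C$ and $\|\xi\hat b\|_{L^1}\le C\ell_n^{-11/8}$. Since $|\mu-k_n|\le12\ell_n^{1/4}k_n$, the first bound in \eqref{b2} follows. The second follows by taking its geometric mean with \eqref{b1}.

The horizontal component of a term of level $n$ in \eqref{datum} is $O(\ell_n^{11/4})$, and it vanishes for $|x|\le\ell_n^{11/8}$. Thus $|v_1^N|\le Cx^2$. Also $|g|\le C|z|^2$. Applying $S_\eps(t)$ gives the first bound in \eqref{b4}. The second follows from it, \eqref{rho}, and the boundedness of $\bar u$ and $G$.

For the remaining estimates, observe that $d^m\Gamma_n^{1/2}$, $0\le m\le4$, is $O(\ell_n^{7m/8})$ in $L^\infty$ and $O(\ell_n^{7m/8+15/16})$ in $L^2$. Also $\rho^{-1}\Gamma_n^{1/2}\le C(1+\ell_n/\ell)$. The level $n$ parts of $\partial_y\bar u_1$, $\partial_yV$ and $\partial_xV$ are bounded by $C\Gamma_n$ times $\ell_n^{5/4}$, $\ell_n^{-3/4}$ and $\ell_n^{-13/4}$, respectively. Sum over $n$, using \eqref{sum}.
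\end{proof}

The next proposition is the key estimate. It reduces the full system to the linear problem of section \ref{sec4}.

\begin{proposition}\label{key}
Let $T\le1$, and suppose that $[\|w_1\|_\rho]_{\sigma_0,T}\le11$. Then
\begin{equation}\label{reduced}
w_1=\K_{\eps,N}w_1+H\cR\sum_nm_n\alpha_n\Phi_n+\mathcal E,\qquad[\|\mathcal E\|_\rho]_{\sigma_1,T}\le C .
\end{equation}
\end{proposition}

\begin{proof}
We use Lemmas \ref{duh} and \ref{back}, and the sum \eqref{sum}, throughout.

\emph{Step 1: the energy of $w$.} We have $w(0)=0$ and
$$\partial_tw+(u\cdot\nabla)w+(u\cdot\nabla)\bar u+\nabla p-\eps\partial_x^2w-\partial_y^2w=\theta e_2 .$$
Apart from the term $\partial_xV$, the entries of $\nabla\bar u$ are $O(1)$ in $L^2$ and $O(\ell^{-3/4})$ in $L^\infty$. Therefore
$$\frac12\frac d{dt}\|w\|_2^2+\|\partial_yw\|_2^2\le\big(C+C\ell^{-3/4}\|w\|_2+\|u_1\partial_xV\|_2\big)\|w\|_2 .$$
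By \eqref{b6}, $\|u_1\partial_xV\|_2\le C\ell^{-13/4}\|w_1\|_\rho+C\ell^{-9/16}\prec-\frac34+\lambda$. The Gronwall inequality gives
\begin{equation}\label{w}
\|w\|_2\le C\ell^{5/4+\lambda},\qquad\|\nabla w_1\|_2=\|\partial_yw\|_2\prec\tfrac14+\lambda .
\end{equation}
Hence $\|\nabla u_1\|_2\prec0$, and by \eqref{aniso},
\begin{equation}\label{ww}
\||w|^2\|_{L^1_xL^2_y}\le C\|w\|_2^{3/2}\|\partial_yw\|_2^{1/2}\prec2+2\lambda,\qquad\|\rho w_1\|_{L^\infty_xL^2_y}\prec\tfrac{11}8 .
\end{equation}

\emph{Step 2: the Duhamel formula.} Put $q=H(u_1u_2)$. Eliminating the pressure, we find
\begin{align}
w_1&=H\cR(u_2^2-u_1^2)+(\partial_x^2-\partial_y^2)\Delta^{-1}\partial_yq-H\partial_x\partial_y\Delta^{-1}\theta,\label{w1}\\
w_2&=-\partial_xq+r,\qquad r=H\big[2\cR(u_1u_2)-(\partial_y-\cR')(u_2^2-u_1^2)+\partial_x^2\Delta^{-1}\theta\big].\label{w2}
\end{align}
We claim that
\begin{equation}\label{q}
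\|H(u_1u_i)\|_\rho+\|\partial_yH(u_1u_i)\|_\rho\prec\tfrac{21}8,\qquad i=1,2 .
\end{equation}
Indeed, $\bar u_1\bar u_i$ and $\partial_y(\bar u_1\bar u_i)$ are $O(\ell^{5/8})$ in $\|\cdot\|_\rho$, by \eqref{rho}, \eqref{b3} and \eqref{b4}. The other three products satisfy
$$\|\bar u_1w_i\|_\rho\prec\tfrac{15}8,\qquad\|w_1\bar u_i\|_\rho\prec\tfrac52,\qquad\|\rho w_1w_i\|_{L^2_xL^1_y}\prec\tfrac{21}8 .$$
This proves \eqref{q}. By \eqref{rho}, the last term of \eqref{w1} also has order $\frac{21}8>\sigma_1$ in $\|\cdot\|_\rho$. So only $H\cR(u_2^2)$ remains to be examined.

Call $F$ \emph{negligible} if $\|H\cR F\|_\rho\prec\sigma_1$. Note that
$$\cR=\partial_y(\partial_x\partial_y\Delta^{-1})=\partial_x(\partial_y^2\Delta^{-1}),\qquad\cR\partial_x=\partial_y^2(\partial_x^2\Delta^{-1}).$$
By these identities and Lemma \ref{mult}, each of the following conditions makes $F$ negligible:
\begin{enumerate}
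\item[(a)] $\|F\|_\rho\prec\frac32+2\lambda$;
\item[(b)] $\|\partial_yF\|_\rho\prec\frac12+2\lambda$, or $\|\partial_xF\|_\rho\prec\frac12+2\lambda$;
\item[(c)] $\|F\|_{L^1_xL^2_y}\prec2+2\lambda$;
\item[(d)] $F=\partial_xF'$ with $\|\partial_yF'\|_\rho\prec\frac32+2\lambda$.
\end{enumerate}
Write
$$u_2^2=V^2+2Vw_2+G_2(G_2+2V)+2G_2w_2+w_2^2 .$$
The last three terms are negligible. They satisfy (b) with order $\frac58$, (a) with order $\frac{15}8$, and (c), respectively.

\emph{Step 3: the term $V^2$.} For $l\ne\bar\jmath$, let $\mu=\mu_j+\mu_l$ and $F=a_ja_l/(\ii\mu)$. We use
\begin{equation}\label{ibp}
\ii\mu Fe^{\ii\mu x}=\partial_x(Fe^{\ii\mu x})-e^{\ii\mu x}\partial_xF .
\end{equation}
Together with \eqref{nonres}, \eqref{b1} and \eqref{rho}, this gives
$$\|\cR(a_ja_le^{\ii\mu x})\|_\rho\le C\|\nabla\partial_yF\|_\rho\le C(\ell_n\ell_{n'})^{1/4}\ell^{5/8}.$$
So the sum of these terms is negligible.

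The other terms add up to $\sum_j|a_j|^2$. By the choice of the twelve pairs,
$$2\sum_{\mu_j>0}|a_j^0|^2=\sum_nm_n\big(\ell_n^{1/2}\omega_n^2\Psi^{(n)}+\alpha_n\Phi_n\big),\qquad\Psi=\frac M2\Big(\sum_{i=1}^8A_i^2+\sum_{i=1}^4B_i^2\Big).$$
The point is that $\Psi$ does not depend on $x$. Set $F_n=m_n\ell_n^{1/2}\chi^2(x/\ell_n^{7/8})\Psi^{(n)}$. By \eqref{b2},
$$\sum_j|a_j|^2=\sum_n(m_n\alpha_n\Phi_n+F_n+F_n'),\qquad|\partial_yF_n'|\le C\ell_n^{-1/2}\big(\ell_n^{1/4}+\mathbf 1_{\{|x|\le2\ell_n^{11/8}\}}\big)\Gamma_n .$$
On the support of $\partial_xF_n$ we have $\rho\le(\ell/\ell_n)^{21/32}$. Thus
$$\sum_n\|\partial_xF_n\|_\rho\le C\sum_n\ell_n^{9/16}(\ell/\ell_n)^{21/32}e^{-t/\ell_n^2}\le C\ell^{9/16}.$$
Next, $\|\partial_yF_n'\|_2\le C\ell_n^{11/16}$ and $\||z|^{-3/4}\partial_yF_n'\|_2\le C\ell_n^{-5/32}$. By \eqref{rho},
$$\|\partial_yF_n'\|_\rho\le C(\ell_n^{11/16})^{1/5}(\ell^{21/32}\ell_n^{-5/32})^{4/5}=C\ell^{21/40}\ell_n^{1/80}.$$
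Both $\frac9{16}$ and $\frac{21}{40}$ exceed $\frac12+2\lambda$. By (b), $V^2-\sum m_n\alpha_n\Phi_n$ is negligible.

\emph{Step 4: reduction of $Vw_2$.} By \eqref{w2},
$$Vw_2=-\partial_x(Vq)+Vr+q\,\partial_xV .$$
The first term satisfies (d), because $\|\partial_y(Vq)\|_\rho\prec\frac{15}8$ by \eqref{q}.

For the second, write $r=r'-\partial_yH(w_2^2-w_1^2)$. The last part has order $3$ in $L^1_xL^2_y$, by \eqref{ww}. Also $\|r'\|_2\prec2$. To see this, use $\|\partial_y(\bar u_i\bar u_j)\|_2+\|\theta\|_2\le C$ and $\|\bar u_iw_j\|_2\prec\frac54$, and apply Lemma \ref{mult} to the products $w_iw_j$. As $V$ is bounded, $Vr$ is negligible by (a) and (c).

For the third term, write
$$q=H(u_1V)+H(\bar u_1G_2+\bar u_1w_2+w_1G_2)+H(w_1w_2).$$
By \eqref{b4}, \eqref{b5} and Lemma \ref{duh}(iii),
\begin{multline*}
\|\partial_xV\,H(\bar u_1G_2+\bar u_1w_2+w_1G_2)\|_2\\
\le Ct\|d^4\partial_xV\|_2+C\|d^2\partial_xV\|_\infty\int_0^t\|w\|_2ds\le C\ell^{7/4}.
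\end{multline*}
Since $\|\rho w_1w_2\|_1\prec\frac{15}4+2\lambda$, Lemma \ref{duh}(ii) gives
$$\|\partial_xV\,H(w_1w_2)\|_{L^1_xL^2_y}\le C\ell^{-13/4}\|\rho H(w_1w_2)\|_{L^1_xL^2_y}\prec2+2\lambda .$$
Thus, up to negligible terms, $Vw_2$ equals
$$\partial_xV\,H(u_1V)=\sum_{j,l}e^{\ii(\mu_j+\mu_l)x}a_j'H^l(u_1a_l),\qquad H^lf=e^{-\ii\mu_lx}H(e^{\ii\mu_lx}f).$$
The operator $H^l$ commutes with derivatives, and its kernel has the same modulus as that of $H$.

\emph{Step 5: the oscillating terms.} For $l\ne\bar\jmath$, put
$$p_{jl}=\frac{a_j'}{\ii(\mu_j+\mu_l)},\qquad F_{jl}=p_{jl}H^l(u_1a_l).$$
If $j$ has level $n$, then $|p_{jl}|+\ell_n^{11/8}|\nabla p_{jl}|\le C\Gamma_n$. We have $\sum_l\|a_l\|_\infty\le C$ and $\sum_{n\ge n_0}\|\Gamma_n\|_\infty\le C\ell^{-1/16}$. By \eqref{b1} and \eqref{b6},
$$\sum_l\|\nabla(u_1a_l)\|_2\le C\|\nabla u_1\|_2+C\ell^{-9/8}\|w_1\|_\rho+C\prec0 .$$
Hence $\sum\|p_{jl}\nabla H^l(u_1a_l)\|_2\prec\frac{31}{16}$. Splitting $u_1=w_1+\bar u_1$, we also get
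$$\sum\|\nabla p_{jl}\,H^l(u_1a_l)\|_\rho\le C\ell^{-11/8}\sum_l\|H^l(w_1a_l)\|_\rho+Ct\sum_{n\ge n_0}\ell_n^{-11/8}\|\Gamma_nd^2\|_2\prec2 .$$
So $\sum\|\nabla F_{jl}\|_\rho\prec\frac{31}{16}$. By \eqref{ibp}, (a) and (d), the sum of the terms with $l\ne\bar\jmath$ is negligible.

\emph{Step 6: the resonant terms.} What is left of $2Vw_2$ is
$$4\operatorname{Re}\sum_{\mu_j>0}a_j'H^{\bar\jmath}(u_1\overline{a_j}).$$
We replace $a_j'$ by $\ii k_na_j^0$, and $a_j$ by $a_j^0$. We then replace the semigroup $e^{\eps\tau(\partial_x-\ii\mu_j)^2}$ in $H^{\bar\jmath}$ by the number $e^{-\eps k_n^2\tau}$. By \eqref{symbol},
$$\big\|\big(e^{\eps\tau(\partial_x-\ii\mu_j)^2}-e^{-\eps k_n^2\tau}\big)f\big\|_2\le C\ell_n^{1/4}\|f\|_2+Ck_n^{-1}\|\partial_xf\|_2 .$$
In view of \eqref{b2} and \eqref{b6}, the $L^2$ norm of the total error is at most
$$C\sum_{n\ge n_0}\Big(\ell_n^{-23/8}e^{-t/(4\ell_n^2)}\int_0^t\|\Gamma_n^{1/2}u_1\|_2ds+\ell_n^{1/2}\int_0^t\|\partial_xu_1\|_2ds\Big)\le C\ell^{13/8},$$
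so it is negligible by (a). After the replacements, the three exponential factors multiply to $e^{-2\eps k_n^2t}$. Since $\ell_n^{1/2}k_n=\ell_n^{-3}$, each pair $(\A,h)$ of level $n$ contributes
$$m_n\ell_n^{-3}b^2\operatorname{Re}\Big[\ii\A^{(n)}H_0\big(u_1\overline{\A^{(n)}}\big)\Big].$$
This is zero for real $\A$. For $\A=A_i\pm\ii B_i$, the real part is $\pm$ the expression in braces in \eqref{defK}, with $f=u_1$. The two values of $b^2$ differ by $\omega_n^2c_i^{(n)}=c_i^{(n)}$. The contributions therefore add up to $\sum_nm_nE_n[u_1]$.

Finally, \eqref{b4} and \eqref{b6} give
$$\sum_{n\ge n_0}\|E_n[\bar u_1]\|_2\le Ct\sum_n\ell_n^{-5/16}e^{-t/\ell_n^2}\le C\ell^{27/16}.$$
So $u_1$ may be replaced by $w_1$, and \eqref{reduced} follows.
\end{proof}

We can now remove the hypothesis and the truncation. Let $u^\eps$ be the velocity in \eqref{visc} for the data $(g+v[\alpha],\theta_0)$, and set
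$$w^\eps[\alpha]=u^\eps-S_\eps(t)(g+v[\alpha]).$$

\begin{proposition}\label{track}
There is $T_1>0$ with the following property. Let $T\le T_1$, and let $\alpha$ be finitely supported, with $|\alpha_n|\le\ell_n^\lambda$ and $[f_\alpha]_{\sigma_0,T}\le10$. Then, for all sufficiently small $\eps$,
$$[\|w_1^\eps[\alpha]-f_\alpha\|_\rho]_{\sigma_0,T}\le\tfrac18 .$$
\end{proposition}

\begin{proof}
Take $N$ beyond the support of $\alpha$. The truncated solution is smooth, so $\|w\|_{L^2\cap L^\infty}\le C_{\eps,N}t$. By \eqref{rho}, $\|w_1\|_\rho\le C_{\eps,N}\ell^{21/8}$. Thus $[\|w_1\|_\rho]_{\sigma_1,T}$ is finite, and $X(T')=[\|w_1\|_\rho]_{\sigma_0,T'}$ is continuous and tends to zero as $T'\to0$.

Suppose that $T'\le T$ and $X(T')\le11$. By \eqref{reduced} and \eqref{falpha},
$$(I-\K_{\eps,N})(w_1-f_\alpha)=\mathcal E+(\K_{\eps,N}-\K)f_\alpha+\sum_n\alpha_n\big(H_\eps\cR(m_n\Phi_n)-H_0\cR\Phi_n\big).$$
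By Lemma \ref{mult}, the finite sum is at most $C_\alpha\sqrt\eps$ in the norm $[\cdot]_{\sigma_1,T'}$. The minimum in \eqref{late} is at most $\eps^{1/25}\ell^{-1/5}$, and $\frac{11}4-\frac15>\sigma_1$. Hence
$$[(\K_{\eps,N}-\K)f_\alpha]_{\sigma_1,T'}\le C[f_\alpha]_{\sigma_0,T}+C\eps^{1/25}[f_\alpha]_{11/4,\infty}.$$
For $\eps$ small, depending on $\alpha$, Proposition \ref{vres} now gives
$$[\|w_1-f_\alpha\|_\rho]_{\sigma_0,T'}\le T^{\lambda/2}[\|w_1-f_\alpha\|_\rho]_{\sigma_1,T'}\le C_1T^{\lambda/2},$$
where $C_1$ is independent of $\alpha,\eps,N,T'$. Choose $T_1$ small enough for Proposition \ref{vres}, and such that $C_1T_1^{\lambda/2}\le\frac18$. Then $X(T')\le10+\frac18$. By continuity, the estimate holds up to $T'=T$. Let $N\to\infty$ at fixed $\eps$, using Lemma \ref{classical}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $T=\ell_J^2\le\min\{T_1,\delta\}$ with $J\ge n_0$, and define the seminorm
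$$\Xi(f)=T^{-\sigma_0/2}\Big(\int_{T/4}^T\|f\|_\rho^2\frac{dt}t\Big)^{1/2}\le[\|f\|_\rho]_{\sigma_0,T}.$$
The map $f\mapsto\tilde f=\ell_J^{\sigma_0-1}f^{(J)}$ is an isometry from $[\cdot]_{\sigma_0,1}$ to $[\cdot]_{\sigma_0,T}$. In the rescaled variables, $\rho$ tends to $1$ as $J\to\infty$. We can thus fix $J$ so that $\Xi(\tilde f^*)\ge\frac78$, with $f^*$ from Proposition \ref{seed}.

Given $p_1<\dots<p_m$, define $\alpha^m$ by
$$\alpha^m_{J+n_{p_i}}=(-1)^{i+1}\ell_J^\lambda\eta_{p_i},\qquad1\le i\le m,$$
all other entries being zero. Then $|\alpha_n^m|\le\ell_n^\lambda$, and by scaling,
$$f_{\alpha^m}=\sum_{i\le m}(-1)^{i+1}\tilde f^{p_i}.$$
In the norm $[\cdot]_{\sigma_0,T}$, this sum is within $\frac1{16}$ of $\tilde f^*$ for odd $m$, and within $\frac1{16}$ of zero for even $m$. So Proposition \ref{track} applies. For all small $\eps$, the number $\Xi(w_1^\eps[\alpha^m])$ is at least $\frac{11}{16}$ if $m$ is odd, and at most $\frac3{16}$ if $m$ is even.

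We choose $p_m$ and $\eps_m$ by induction. Once $p_1,\dots,p_m$ are fixed, take $\eps_m<1/m$ for which the last statement holds. If an admissible sequence $\alpha$ agrees with $\alpha^m$ below level $n$, then $\|v[\alpha]-v[\alpha^m]\|_2\le C\ell_n$. By Lemma \ref{classical}, we can take $p_{m+1}$ so large that agreement below level $J+n_{p_{m+1}}$ implies
$$\Xi\big(w_1^{\eps_m}[\alpha]-w_1^{\eps_m}[\alpha^m]\big)\le\tfrac1{16}.$$
Let $\alpha=\lim_m\alpha^m$ and $v=v[\alpha]$. For this fixed datum,
\begin{equation}\label{osc}
\Xi(w_1^{\eps_m}[\alpha])\ge\tfrac58\quad(m\text{ odd}),\qquad\Xi(w_1^{\eps_m}[\alpha])\le\tfrac14\quad(m\text{ even}).
\end{equation}

The linear part $S_\eps(t)(g+v)$ converges in $C([0,T];L^2)$ as $\eps\to0$. By Theorem \ref{thm1}, the odd and the even subsequences have strong limit points, which are global Leray solutions with data $(g+v,\theta_0)$. By \eqref{osc}, their velocities differ on $\R^2\times(T/4,T)$. Hence $u^\eps$ has no limit in distributions on $\R^2\times(0,\delta)$.

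Finally, $\eps\mapsto U^\eps$ is a continuous curve in the Fr\'echet space $C([0,\infty);L^2)$, and its image is precompact by Theorem \ref{thm1}. The set of limit points,
$$\bigcap_{\eta>0}\overline{\{U^\eps:0<\eps\le\eta\}},$$
is a nested intersection of compact connected sets, so it is compact and connected. As it contains two distinct points, it has the cardinality of the continuum. This completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math., \textbf{196} (2022), 415--455.

\bibitem{ACM} D. Albritton, M. Colombo, G. Mescolini, \emph{Vanishing viscosity non-unique solutions to the forced 2D Euler equations}, preprint, 2025.

\bibitem{BTW} C. Bardos, E. S. Titi, E. Wiedemann, \emph{The vanishing viscosity as a selection principle for the Euler equations: the case of 3D shear flow}, C. R. Math. Acad. Sci. Paris, \textbf{350} (2012), 757--760.

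\bibitem{BP} J. Bourgain, N. Pavlovi\'c, \emph{Ill-posedness of the Navier--Stokes equations in a critical space in 3D}, J. Funct. Anal., \textbf{255} (2008), 2233--2247.

\bibitem{CD} J. R. Cannon, E. DiBenedetto, \emph{The initial value problem for the Boussinesq equations with data in $L^p$}, Lecture Notes in Math., \textbf{771}, Springer, 1980, 129--144.

\bibitem{CG} C. Cao, Y. Guo, \emph{On the two-dimensional Navier--Stokes equations with horizontal viscosity}, arXiv:2507.02775.

\bibitem{CW} C. Cao, J. Wu, \emph{Global regularity for the two-dimensional anisotropic Boussinesq equations with vertical dissipation}, Arch. Ration. Mech. Anal., \textbf{208} (2013), 985--1004.

\bibitem{CHAE} D. Chae, \emph{Global regularity for the 2D Boussinesq equations with partial viscosity terms}, Adv. Math., \textbf{203} (2006), 497--513.

\bibitem{CH} J. Chen, T. Y. Hou, \emph{Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data}, arXiv:2210.07191.

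\bibitem{CP} M. P. Coiculescu, S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data}, arXiv:2503.14699.

\bibitem{CCS} M. Colombo, G. Crippa, M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE, \textbf{9} (2023).

\bibitem{DP1} R. Danchin, M. Paicu, \emph{Les th\'eor\`emes de Leray et de Fujita--Kato pour le syst\`eme de Boussinesq partiellement visqueux}, Bull. Soc. Math. France, \textbf{136} (2008), 261--309.

\bibitem{DP2} R. Danchin, M. Paicu, \emph{Global existence results for the anisotropic Boussinesq system in dimension two}, Math. Models Methods Appl. Sci., \textbf{21} (2011), 421--457.

\bibitem{DW} J. Demmel, E. Wiedemann, \emph{Energy rigidity and weak-strong uniqueness for the 2D anisotropic Navier--Stokes equations}, arXiv:2608.19931.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math., \textbf{98} (1989), 511--547.

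\bibitem{HL} T. Y. Hou, C. Li, \emph{Global well-posedness of the viscous Boussinesq equations}, Discrete Contin. Dyn. Syst., \textbf{12} (2005), 1--12.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations}, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}, arXiv:2509.25116.

\bibitem{IFT} D. Iftimie, \emph{A uniqueness result for the Navier--Stokes equations with vanishing vertical viscosity}, SIAM J. Math. Anal., \textbf{33} (2002), 1483--1493.

\bibitem{JS} H. Jia, V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal., \textbf{268} (2015), 3734--3766.

\bibitem{LLT} A. Larios, E. Lunasin, E. S. Titi, \emph{Global well-posedness for the 2D Boussinesq system with anisotropic viscosity and without heat diffusion}, J. Differential Equations, \textbf{255} (2013), 2636--2654.

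\bibitem{LT} J. Li, E. S. Titi, \emph{Global well-posedness of the 2D Boussinesq equations with vertical dissipation}, Arch. Ration. Mech. Anal., \textbf{220} (2016), 983--1001.

\bibitem{LZZ} S. Liang, P. Zhang, R. Zhu, \emph{Deterministic and stochastic 2D Navier--Stokes equations with anisotropic viscosity}, J. Differential Equations, \textbf{275} (2021), 473--508.

\bibitem{PLL} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}, Oxford University Press, 1996.

\bibitem{PED} J. Pedlosky, \emph{Geophysical Fluid Dynamics}, Springer, 1987.

\bibitem{ST} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem{TEM} R. Temam, \emph{Infinite-Dimensional Dynamical Systems in Mechanics and Physics}, 2nd ed., Springer, 1997.

\bibitem{VES} E. Vesentini, \emph{On the subharmonicity of the spectral radius}, Boll. Un. Mat. Ital. (4), \textbf{1} (1968), 427--429.

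\bibitem{VIS} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Part I}, arXiv:1805.09426.

\end{thebibliography}

\end{document}
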